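\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title[Control from hypersurfaces, curves and sparse times]{Control for heat equations from hypersurfaces, curves and sparse sets of times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how thin the support of a null control for the heat equation can be, on a compact manifold of dimension $d\geq2$ with a Lipschitz metric. Conditions on the Hausdorff dimension stop at $d-1$, because of nodal sets. We prove a spectral inequality at this critical dimension. It shows that a hypersurface is a control set as soon as it has, at one point, a corner or a contact with the boundary whose angle satisfies Brjuno's condition. Hence almost every hyperplane section of a $C^{1,1}$ domain is a control set, which extends Dolecki's one-dimensional theorem to all dimensions. We also show that one scalar control, carried by a point moving along a random smooth path, is almost surely enough. Finally we characterise the sets of times from which the equation can be controlled: they are those containing an increasing sequence with $\sum 2^{-n}\log\frac1{t_{n+1}-t_n}<\infty$. With any other set of times, no nonzero state can be driven to rest.
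\end{abstract}

\maketitle

\section{Introduction}

How thin can a set be, in space or in time, if the heat equation is to be observed or controlled from it? We study this question in the setting of Burq and Moyano \cite{BM}. Thus $M$ is a compact connected manifold of class $W^{2,\infty}$ and dimension $d\geq2$, with or without boundary, $g$ is a Lipschitz metric, $\kappa$ is a positive Lipschitz density, and
$$\Delta=\kappa^{-1}\dv(\kappa g^{-1}\nabla)$$
carries the Dirichlet or the Neumann condition when $\partial M\neq\emptyset$. We write $\|\cdot\|$ for the norm of the real space $L^2(M,\kappa\,dx)$ and fix an orthonormal basis with $-\Delta e_k=\lambda_k^2e_k$. The span of the $e_k$ with $\lambda_k\leq\Lambda$ is $V_\Lambda$, the orthogonal projector onto it is $\Pi_\Lambda$, and $\Pi^\Lambda=1-\Pi_\Lambda$. Controls are finite signed measures $\mu$ on $(0,T)\times M$. The solution of
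\begin{equation}\label{heat}
(\partial_t-\Delta)y=\mu,\qquad y|_{t=0}=y_0\in L^2(M),
\end{equation}
is defined for $t\geq0$ by
\begin{equation}\label{duhamel}
(y(t),e_k)=e^{-\lambda_k^2t}(y_0,e_k)+\int_{(0,t]\times M}e^{-\lambda_k^2(t-t')}e_k(x)\,d\mu(t',x).
\end{equation}

Null controllability from open sets goes back to \cite{LR,JL}, and from sets of positive measure, for analytic coefficients, to \cite{AE,AEWZ}. Using the work of Logunov and Malinnikova \cite{LM}, Burq and Moyano reached Lipschitz coefficients and sets of dimension larger than $d-\delta$, for some small $\delta>0$. For the flat Laplacian, Green, Le Balc'h, Martin and Orsoni \cite{GLMO} reached every dimension larger than $d-1$, and built particular observable sets of lower dimension. Logarithmic refinements are in \cite{HWW,Crit}.

No condition on size alone can cover hypersurfaces, since the nodal set of an eigenfunction is not observable. On an interval, hypersurfaces are points, and Dolecki \cite{Do} showed that the answer is arithmetic and is positive for almost every point. For $d\geq2$, the null controllability results from a fixed hypersurface that we know of rely on separation of variables \cite{Sa}; see \cite{CZ} for approximate controllability. Our main purpose is to treat general geometries.

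Write $y=(\rho\cos\varphi,\rho\sin\varphi,z)\in\R^2\times\R^{d-2}$, and let $P_\theta$ be the closed half-hyperplane $\{\varphi=\theta,\ \rho\geq0\}$.

\begin{defi}\label{def}
A set $E\subset M$ \emph{has the angle $\theta$ at $x_0$} if, in a chart centred at $x_0$ with $g(0)=\mathrm{Id}$, there are $C>0$ and $\gamma\in(0,1]$ such that
\begin{equation}\label{dense}
\dist(y,E)\leq C|y|^{1+\gamma}\qquad\text{for all $y\in W$ close to $0$},
\end{equation}
where
\begin{itemize}
\item either $x_0\notin\partial M$, $\theta\in(0,2\pi)$ and $W=P_0\cup P_\theta$,
\item or $x_0\in\partial M$, $M=\{y_2\geq0\}$ in the chart, $\theta\in(0,\pi)$ and $W=P_\theta$.
\end{itemize}
\end{defi}

The examples to keep in mind are a $C^{1,\gamma}$ hypersurface which meets $\partial M$ at the angle $\theta$, two such hypersurfaces which cross, and a hypersurface with a crease. For $\theta/\pi$ irrational and $N\geq1$, set
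$$\omega_\theta(N)=\min_{1\leq j\leq N}|\sin j\theta|,\qquad \beta(N)=\sqrt N+\log\frac1{\omega_\theta(N)}.$$
We call $\theta$ a \emph{Brjuno angle} \cite{Br} if
\begin{equation}\label{brjuno}
\sum_{p\geq0}2^{-p}\log\frac1{\omega_\theta(2^p)}<\infty .
\end{equation}
Almost every $\theta$ is Diophantine, meaning that $\omega_\theta(N)\geq cN^{-a}$ for some $c,a>0$. Such angles satisfy \eqref{brjuno}, and $\beta(N)\leq C\sqrt N$.

For $\phi=\sum_{\lambda_k\leq\Lambda}u_ke_k$ we put $U_\phi(s,x)=\sum u_k\cosh(\lambda_ks)e_k(x)$. The basic estimate of the paper is the following.

\begin{thm}\label{spectral}
Assume that $E$ has the angle $\theta$ at some point, with $\theta/\pi$ irrational. There is $C\geq1$ such that for all $\Lambda\geq1$ and $\phi\in V_\Lambda$,
\begin{equation}\label{spec}
\|\phi\|\leq e^{C\Lambda\beta(C\Lambda)}\sup_{|s|\leq1,\ x\in E}|U_\phi(s,x)|.
\end{equation}
\end{thm}

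For Diophantine angles the constant is $e^{C\Lambda^{3/2}}$, which the dissipation $e^{-t\Lambda^2}$ overcomes. Condition \eqref{brjuno} is what is needed to iterate this in finite time.

\begin{thm}[Observability and null controllability from hypersurfaces]\label{control}
Assume that $E$ has a Brjuno angle at some point. Let $\nu$ be a finite positive measure on $M$ such that, for some $c,D>0$,
\begin{equation}\label{lower}
\nu(B(x,\rho))\geq c\rho^D,\qquad x\in E,\quad 0<\rho\leq1,
\end{equation}
for instance the area measure of one of the hypersurfaces above. For every $T>0$ and every $J\subset(0,T)$ of positive measure, there is $C_J$ such that
\begin{equation}\label{obs}
\|e^{T\Delta}u_0\|\leq C_J\int_J\int_M|e^{t\Delta}u_0|\,d\nu\,dt,\qquad u_0\in L^2(M).
\end{equation}
For every $y_0\in L^2(M)$ there is a bounded function $f$ such that the solution of \eqref{heat} with $\mu=f\,1_J\,dt\,d\nu$ satisfies $y(T)=0$. If the angle is Diophantine and $J=(0,T)$, one can take $C_J=e^{C(1+T^{-3})}$.
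\end{thm}

We call a subset of a hypersurface a \emph{control set} if \eqref{obs} and null controllability hold for its area measure, for all $T$ and $J$.

\begin{rem}
For $d\geq3$ no arithmetic is needed in general. If a $C^{1,\gamma}$ hypersurface meets $\partial M$ transversally, and the angle is not constant along some connected piece of the intersection, then it takes a Brjuno value. The hypersurface is then a control set, and so are all $C^{1,\gamma}$ hypersurfaces which are $C^1$-close to it.
\end{rem}

\begin{rem}
Some condition on $\theta$ is necessary. Let $E$ consist of two radii of the unit disc making the angle $\theta$. For each $q\geq1$, the disc has a Dirichlet eigenfunction of the form $R(\rho)\sin q\varphi$ with eigenvalue $O(q^2)$. Testing \eqref{obs} on these shows that it fails for every $T$ when $\theta/\pi$ is rational, or when $\limsup q^{-2}\log(1/|\sin q\theta|)=\infty$. We do not know whether \eqref{brjuno} and the exponent $3/2$ are optimal for Lipschitz metrics.
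\end{rem}

Dolecki's theorem now extends to all dimensions.

\begin{thm}[Almost every hyperplane]\label{planes}
Let $M=\overline\Omega$, where $\Omega\subset\R^d$ is a bounded $C^{1,1}$ domain. For almost every affine hyperplane $H$, every connected component of $H\cap\Omega$ is a control set. If moreover $\Delta$ is the flat Laplacian and $\partial\Omega$ is real analytic, then every measurable subset of $H\cap\Omega$ of positive area is a control set.
\end{thm}

We next go below the critical dimension. One point at rest never suffices when $d\geq2$, by Weyl's law and M\"untz's theorem. Khapalov \cite{Kh} constructed special trajectories along which a moving point sensor observes the heat equation. We show that a random smooth trajectory has this property. Let $\Gamma_0(t)$, $0\leq t\leq T$, be a $C^\infty$ path in a coordinate patch of the interior of $M$. Take $\psi\in C_0^\infty(-1,1)$ with $\psi(0)=1$, and independent vectors $\xi_{j,i}$, uniformly distributed in the unit ball of $\R^d$. Set
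\begin{equation}\label{path}
\Gamma(t)=\Gamma_0(t)+\sum_{j\geq j_0}2^{-j^2}\sum_{i=0}^{n_j}\psi\Big(\frac{n_jt}T-i\Big)\,\xi_{j,i},\qquad n_j=2^{(d+4)j}.
\end{equation}
This path is $C^\infty$, and tends to $\Gamma_0$ in $C^\infty$ as $j_0\to\infty$, uniformly in the $\xi_{j,i}$. We fix $j_0$ so that all the paths \eqref{path} stay in a compact subset $Q$ of the patch.

\begin{thm}[One scalar control on a smooth path]\label{moving}
Almost surely, the following holds. For every $y_0\in L^2(M)$ there is $f\in L^\infty(0,T)$ such that the solution of \eqref{heat} with $\mu=f(t)\,dt\,\delta_{x=\Gamma(t)}$ satisfies $y(T)=0$.
\end{thm}

Our last result concerns time. Sets of times of positive measure suffice \cite{Wa,PW}, while finite sets do not \cite{QW}. By \cite[Theorem 4]{BM}, so does an increasing sequence with $t_{n+1}-t_n\geq c\,(t_n-t_{n-1})$. We give a necessary and sufficient condition.

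\begin{thm}[Characterisation of the control times]\label{times}
Let $E\subset M$ have positive measure and not be dense. Let $J$ be any subset of $(0,T)$.
\begin{enumerate}
\item[(i)] Assume that $J$ contains an increasing sequence $(t_n)$ with
\begin{equation}\label{timecond}
\sum_{n\geq0}2^{-n}\log\frac1{t_{n+1}-t_n}<\infty .
\end{equation}
Then for every $y_0\in L^2(M)$ there are $f_n\in L^\infty(E)$, with $\sum\|f_n\|_{L^\infty}\leq C\|y_0\|$, such that the solution of \eqref{heat} with $\mu=\sum\delta_{t=t_n}\otimes f_n1_E\,\kappa\,dx$ satisfies $y(T)=0$.
\item[(ii)] Assume that $J$ contains no such sequence. If $\mu$ is carried by $\overline J\times\overline E$ and $y(T)=0$, then $y_0=0$.
\end{enumerate}
\end{thm}

For example, for $a>1$ the times $T-\exp(-a^n)$ allow null controllability if and only if $a<2$. The times $T/n$ do not allow it.

The paper is organised as follows. Section \ref{sec2} proves Theorem \ref{spectral} on closed manifolds. Uniqueness from two hyperplanes at an irrational angle is a classical consequence of the reflection principle, see \cite{FGJ}, and the same small divisors occur in the analytic Goursat problem \cite{Le,ER}. What is new is a quantitative version for Lipschitz coefficients with a loss $e^{o(\Lambda^2)}$. Zooming in until the solution is close to one homogeneous polynomial would lose at least $e^{C\Lambda^2}$. We stop instead at a scale where about $\sqrt\Lambda$ degrees of homogeneity coexist, and separate them by complex analysis. Section \ref{sec3} treats boundaries, by means of the double manifold of \cite{BM}. Section \ref{sec4} deduces the observability estimates, by variants of the iterations in \cite{LR,Mi,PW,AEWZ}. Section \ref{sec5} contains the duality argument and the proof of Theorem \ref{times}.

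\section{Proof of the spectral inequality for closed manifolds}\label{sec2}

\subsection{Known estimates}
We use two results of \cite{BM}, which hold with or without boundary. By Theorem 1 there, for each $m>0$ there is $C$ such that
\begin{equation}\label{BMspec}
\|\phi\|_{L^\infty(M)}\leq e^{C\Lambda}\|\phi\|_{L^1(O)},\qquad \phi\in V_\Lambda,\quad\Lambda\geq1,\quad |O|\geq m .
\end{equation}
By Sections 2 and 3 there, we can fix $\sigma>0$ such that
\begin{equation}\label{sob}
\|v\|_{W^{1,\infty}(M)}\leq C\|v\|_{\cH^\sigma},\qquad \|v\|_{\cH^\sigma}^2=\sum(1+\lambda_k)^{2\sigma}(v,e_k)^2 .
\end{equation}

We also use the doubling inequality of Garofalo and Lin \cite{GL}. Let $A$ be a symmetric, uniformly elliptic, Lipschitz matrix on a ball $B_R$, let $U\not\equiv0$ solve
\begin{equation}\label{ell}
\dv(A\nabla U)=0,
\end{equation}
and put $S(r)=\sup_{B_r}|U|$. There are $r_0\in(0,R/4)$ and $C$, depending only on $R$, the dimension and the bounds on $A$, such that
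\begin{equation}\label{GL}
\frac{S(er)}{S(r)}\leq C\Big(\frac{S(R)}{S(r_0)}\Big)^C,\qquad 0<r\leq r_0 .
\end{equation}

\begin{lem}\label{doubling}
Let $Q$ be a compact subset of a coordinate patch of the interior of $M$. There are $r_0,C>0$ with the following property. Let $\Lambda\geq1$, let $\phi\in V_\Lambda$ with $\|\phi\|=1$, and let $U$ be either $U_\phi$ or $\int_0^sU_\phi\,ds'$. Then $|U|+|\nabla_{s,x}U|\leq e^{C\Lambda}$ for $|s|\leq1$, and for balls centred on $\{0\}\times Q$,
$$S(r_0)\geq e^{-C\Lambda},\qquad S(er)\leq e^{C\Lambda}S(r)\quad(0<r\leq r_0).$$
\end{lem}

\begin{proof}
Both functions solve \eqref{ell} in the variables $(s,x)$, with $A=\kappa\operatorname{diag}(1,g^{-1})$. The upper bound follows from \eqref{sob}. On $\{s=0\}$, either $U$ or $\partial_sU$ equals $\phi$. So \eqref{BMspec}, together with the interior gradient estimate in the second case, gives $S(r_0)\geq e^{-C\Lambda}$. Now apply \eqref{GL}.
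\end{proof}

\subsection{Spherical harmonics on a wedge}
In the next two subsections $n\geq3$, $\theta/\pi$ is irrational, and $W=P_0\cup P_\theta$ is the wedge in $\R^n=\R^2\times\R^{n-2}$. The unit sphere $\Sp$ carries its normalised measure, and $\Delta_0$ is the flat Laplacian.

\begin{lem}\label{wedge}
Every homogeneous harmonic polynomial $Y$ of degree $m\geq1$ satisfies
$$\|Y\|_{L^2(\Sp)}\leq\frac{3\sqrt{m+1}}{\omega_\theta(m)}\,\sup_{W\cap\Sp}|Y| .$$
\end{lem}

\begin{proof}
Suppose first that $Y$ is even with respect to a hyperplane, say $H=\{x_1=0\}$, and let $p=Y|_H$. Then
$$Y=\sum_{2k\leq m}\frac{(-1)^kx_1^{2k}}{(2k)!}\,\Delta_0^kp .$$
Put $|\sum c_ax^a|_F^2=\sum a!\,c_a^2$. The polynomials $e^{-\Delta_0/2}x^a$ are the Hermite polynomials. Hence the $L^2$ norm of a polynomial $h$ for the standard Gaussian measure is $\|h\|_G=|e^{\Delta_0/2}h|_F$. Since $\binom{2k}k\geq4^k/(2k+1)$,
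$$\|Y\|_G^2=\sum_{2k\leq m}\frac{|\Delta_0^kp|_F^2}{(2k)!}\leq(m+1)\sum_{2k\leq m}\frac{|\Delta_0^kp|_F^2}{4^kk!^2}=(m+1)\|p\|_G^2 .$$
For a homogeneous polynomial of degree $m$ in $l$ variables, $\|h\|_G^2$ is $l(l+2)\cdots(l+2m-2)$ times the mean of $h^2$ on the unit sphere. This factor increases with $l$. Therefore
\begin{equation}\label{even}
\|Y\|_{L^2(\Sp)}\leq\sqrt{m+1}\,\sup_{H\cap\Sp}|Y| .
\end{equation}

For general $Y$, let $b=\sqrt{m+1}\sup_{W\cap\Sp}|Y|$. Let $R_0,R_\theta$ be the reflections in the hyperplanes containing $P_0$ and $P_\theta$. The union of these hyperplanes is $W\cup(-W)$, and $|Y|$ is an even function. So \eqref{even} shows that $Y+Y\circ R_0$ and $Y+Y\circ R_\theta$ have $L^2(\Sp)$ norm at most $2b$. Hence
$$Y-Y\circ R_\theta R_0=(Y+Y\circ R_0)-(Y+Y\circ R_\theta)\circ R_0$$
has norm at most $4b$. Expand $Y=\sum_{|j|\leq m}Y^{(j)}$ in Fourier series in $\varphi$. The map $R_\theta R_0$ is the rotation by $2\theta$, and $|1-e^{2ij\theta}|=2|\sin j\theta|$. Thus $Y-Y^{(0)}$ has norm at most $2b/\omega_\theta(m)$. Finally $Y^{(0)}$ is the average in $\varphi$ of $\frac12(Y+Y\circ R_0)$, so its norm is at most $b$.
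\end{proof}

\subsection{Propagation of smallness from a wedge}

\begin{prop}\label{local}
Let $A$ be symmetric, uniformly elliptic and Lipschitz on $B_{er_0}\subset\R^n$, with $A(0)=\mathrm{Id}$. Let $F\subset B_{r_0}$ satisfy $\dist(y,F)\leq C_0|y|^{1+\gamma}$ for all $y\in W$ close to $0$, where $0<\gamma\leq1$. There is $C$ such that, if $N\geq1$ and $U$ is a bounded solution of \eqref{ell} with
\begin{equation}\label{dbl}
S(er)\leq e^NS(r),\qquad0<r\leq r_0,
\end{equation}
then
$$S(r_0)\leq e^{CN\beta(5N)}\sup_F|U| .$$
\end{prop}

\begin{proof}
We may assume that $S(r_0)>0$ and, at the price of a larger $C$, that $N$ is large. Put $t_*=C_1\beta(5N)$, where the large constant $C_1$ is chosen at the end. The letter $K$ stands for quantities $e^{C\sqrt N}$, with $C$ independent of $N$, $U$ and $C_1$. In particular $K$ absorbs powers of $N$. Let $\cA_j=\{e^{-j}<|x|<e^j\}$.

\smallskip
\emph{Step 1: choice of the scale.} By \eqref{dbl},
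\begin{equation}\label{dbl2}
S(r')\leq e^{N(1+\log(r'/r))}S(r),\qquad 0<r\leq r'\leq r_0 .
\end{equation}
Let $t_0$ maximise the function
$$t\mapsto\log S(e^{-t})-\sqrt N\,(t-t_*)^2,\qquad t\geq\log(1/r_0).$$
Since $S$ is nondecreasing, $t_0\leq t_*$. Comparing with the value at $t_*$ and using \eqref{dbl2}, we get $\sqrt N(t_*-t_0)^2\leq N(1+t_*-t_0)$. Hence $t_*-t_0\leq2\sqrt N$. Set
$$r=e^{-t_0},\qquad \ell=2\sqrt N\,(t_*-t_0),\qquad V(x)=\frac{U(rx)}{S(r)} .$$
Then $0\leq\ell\leq4N$ and $e^{-t_*}\leq r\leq e^{-t_*/2}$. Maximality of $t_0$ means that $S(re^t)\leq e^{\ell t+\sqrt Nt^2}S(r)$ whenever $re^t\leq r_0$. Together with the maximum principle, this gives
\begin{equation}\label{V}
\sup_\Sp|V|=1,\qquad |V(x)|\leq K|x|^\ell\quad\text{on }\cA_3 .
\end{equation}

\smallskip
\emph{Step 2: harmonic approximation with the weight $|x|^\ell$.} On balls of radius $1/N$ contained in $\cA_3$, the weight $|x|^\ell$ varies by a bounded factor. Interior $W^{2,p}$ estimates on these balls give
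\begin{equation}\label{gradV}
\big\||x|^{-\ell}\nabla V\big\|_{L^\infty(\cA_2)}+\big\||x|^{-\ell}\nabla^2V\big\|_{L^n(\cA_2)}\leq K .
\end{equation}
The matrix $A(rx)-\mathrm{Id}$ and its gradient are $O(r)$ on $\cA_3$. So $f=\Delta_0V$ satisfies $\||x|^{-\ell}f\|_{L^n(\cA_2)}\leq Kr$.

In the coordinates $x=e^t\zeta$, $\zeta\in\Sp$, the operator $|x|^2\Delta_0$ acts on spherical harmonics of degree $m$ as $(\partial_t-m)(\partial_t+m+n-2)$. For every real $a$, the operator $\partial_t-a$ has a right inverse of norm at most $4$ on $L^2((-2,2),e^{-2\ell t}dt)$: integrate from $-2$ if $a\leq\ell$, and from $2$ otherwise. Applying this twice in each degree, we find $v$ with
$$\Delta_0v=f\ \text{ in }\cA_2,\qquad \big\||x|^{-\ell}v\big\|_{L^2(\cA_2)}\leq Kr .$$
The function $h=V-v$ is harmonic in $\cA_2$. Interior estimates on balls of radius $1/N$ now give
\begin{equation}\label{vh}
|v|\leq Kr|x|^\ell,\qquad |h|+|\nabla h|\leq K|x|^\ell\qquad\text{on }\overline{\cA_1}.
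\end{equation}

\smallskip
\emph{Step 3: the homogeneous components of $h$.} Write the Laurent expansion
$$h(\rho\zeta)=\sum_{q\in\mathbb Z}\rho^qY_q(\zeta).$$
Here $Y_m$ and $Y_{2-n-m}$ are spherical harmonics of degree $m\geq0$, and $Y_q=0$ for $2-n<q<0$. Let $q,q'$ be the two exponents attached to a degree $m$, in either order. The component of degree $m$ of $(\rho\partial_\rho-q')h$ is $(q-q')\rho^qY_q$, and $|q-q'|\geq\max(1,|q'|)$. Using \eqref{vh} at $\rho=e^{\pm1}$, we obtain $\|Y_q\|_{L^2(\Sp)}\leq Ke^{-|q-\ell|}$. A spherical harmonic of degree $m$ satisfies
\begin{equation}\label{supY}
\|Y\|_{L^\infty(\Sp)}\leq C(1+m)^{n/2}\|Y\|_{L^2(\Sp)} .
\end{equation}
The degree of $Y_q$ is at most $|q|\leq4N+|q-\ell|$. Consequently
\begin{equation}\label{Yq}
\|Y_q\|_{L^\infty(\Sp)}\leq Ke^{-\frac34|q-\ell|}.
\end{equation}

\smallskip
\emph{Step 4: separation of the components on the wedge.} Assume that
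\begin{equation}\label{absurd}
\sup_F|U|\leq e^{-2N}r^\gamma S(r).
\end{equation}
Fix $\zeta\in W\cap\Sp$ and let $|\log\rho|\leq1/2$. There is a point of $r^{-1}F$ within distance $Cr^\gamma\leq1/N$ of $\rho\zeta$. At that point $|V|\leq e^{-2N}r^\gamma\leq r^\gamma\rho^\ell$. By \eqref{gradV} and \eqref{vh}, it follows that $|h(\rho\zeta)|\leq Kr^\gamma\rho^\ell$. Consider
$$G(w)=\sum_{q\in\mathbb Z}Y_q(\zeta)\,e^{(q-\ell)w}.$$
By \eqref{Yq}, $G$ is holomorphic and bounded by $K$ in the strip $|\operatorname{Re}w|\leq1/2$. We have just shown that $|G|\leq Kr^\gamma$ on $[-1/2,1/2]$. The two-constants theorem, in each half-strip, gives $|G|\leq Kr^{\alpha\gamma}$ on $[-i\pi,i\pi]$, with an absolute $\alpha\in(0,1)$. Since
$$Y_q(\zeta)=\frac1{2\pi}\int_{-\pi}^\pi G(it)\,e^{-i(q-\ell)t}\,dt,$$
we get $\sup_{W\cap\Sp}|Y_q|\leq Kr^{\alpha\gamma}$ for all $q$.

If $|q-\ell|\leq N$, the degree of $Y_q$ is at most $5N$, and we estimate $Y_q$ by Lemma \ref{wedge} and \eqref{supY}. For the other $q$ we use \eqref{Yq}. With \eqref{V} and \eqref{vh}, this yields
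$$1\leq\sup_\Sp|v|+\sum_q\|Y_q\|_{L^\infty(\Sp)}\leq\frac{K\,r^{\alpha\gamma}}{\omega_\theta(5N)}+Ke^{-3N/4}.$$
The last term is less than $1/2$ for large $N$. Since $r\leq e^{-C_1\beta(5N)/2}$, the other one is less than $1/2$ when $C_1$ is large. So \eqref{absurd} is false. By \eqref{dbl2} and $r\geq e^{-t_*}$,
$$\sup_F|U|\geq e^{-2N-t_*}\,e^{-N(1+t_*)}S(r_0)\geq e^{-CN\beta(5N)}S(r_0).\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{spectral} at an interior point}\label{interior}
Work in the chart of Definition \ref{def}, and let $\|\phi\|=1$. The function $U_\phi$ solves \eqref{ell} in $n=d+1$ variables, with $A=\kappa(0)^{-1}\kappa\operatorname{diag}(1,g^{-1})$, and $A(0)=\mathrm{Id}$. We count $s$ among the variables $z$ along the edge of the wedge. By \eqref{dense}, the set $F=((-1,1)\times E)\cap B_{r_0}$ satisfies the assumption of Proposition \ref{local}. Lemma \ref{doubling} gives \eqref{dbl} with $N=C\Lambda$, and $S(r_0)\geq e^{-C\Lambda}$. This proves \eqref{spec}.

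\section{Manifolds with boundary}\label{sec3}

\subsection{End of the proof of Theorem \ref{spectral}}
Let $x_0\in\partial M$. By \cite[Section 3]{BM}, two copies of $M$ can be glued along $\partial M$ into a closed $W^{2,\infty}$ manifold $\widetilde M$ with Lipschitz metric and density. The odd (Dirichlet) or even (Neumann) extension of $e_k$ is an eigenfunction on $\widetilde M$ with the same eigenvalue. There is a chart centred at $x_0$ in which the two copies are $\{\pm y_2\geq0\}$ and are exchanged by $y_2\mapsto-y_2$. In this chart the metric is block diagonal on $\{y_2=0\}$, with $g_{22}=1$.

After a linear change of the variables other than $y_2$, we have $g(0)=\mathrm{Id}$. On $M$, this chart and the one in Definition \ref{def} differ by a map $y\mapsto Ry+O(|y|^2)$, where $R$ is orthogonal and preserves $\{y_2\geq0\}$. After a further orthogonal change of the tangential variables, we may assume $R=\mathrm{Id}$. Then the union $\widetilde E$ of $E$ and its mirror image satisfies \eqref{dense} with $W=P_\theta\cup P_{-\theta}$. So $\widetilde E$ has the angle $2\theta$ at the interior point $x_0$ of $\widetilde M$. The extension of $U_\phi$ has the same supremum over $\widetilde E$ as over $E$, and $\omega_{2\theta}(N)\geq\omega_\theta(2N)$. The result follows from Section \ref{interior}.\qed

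\medskip
Let us call a finite positive measure $\nu$ \emph{admissible} if there is a nondecreasing function $\Phi$ on $[1,\infty)$ such that
\begin{equation}\label{Phi}
\Phi(\Lambda)\geq\Lambda^{3/2},\qquad\sum_{p\geq0}4^{-p}\Phi(2^p)<\infty,
\end{equation}
\begin{equation}\label{specnu}
\|\phi\|\leq e^{\Phi(\Lambda)}\sup_{|s|\leq1}\|U_\phi(s,\cdot)\|_{L^1(\nu)},\qquad\phi\in V_\Lambda,\quad\Lambda\geq1 .
\end{equation}

\begin{cor}\label{adm}
The measure $\nu$ of Theorem \ref{control} is admissible, with $\Phi(\Lambda)=C\Lambda\beta(C\Lambda)$.
\end{cor}

\begin{proof}
Let $\|\phi\|=1$. By Theorem \ref{spectral}, there are $|s|\leq1$ and $x\in E$ with $|U_\phi(s,x)|\geq\varepsilon:=\frac12e^{-C\Lambda\beta(C\Lambda)}$. By \eqref{sob}, $|U_\phi(s,\cdot)|\geq\varepsilon/2$ on the ball $B(x,\varepsilon e^{-C'\Lambda})$. Now \eqref{lower} gives \eqref{specnu}, and \eqref{brjuno} gives \eqref{Phi}.
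\end{proof}

\subsection{Hyperplane sections}
We need the following form of Vessella's inequality \cite{Ve}; see also \cite{AE}. Let $G\subset\mathbb C^k$ be open and connected, let $G_0\subset G$ be compact, and let $m>0$. There are $C$ and $\alpha\in(0,1)$ such that, for all holomorphic $\psi$ on $G$ and all $Z\subset G_0\cap\R^k$ with $|Z|\geq m$,
\begin{equation}\label{vess}
\sup_{G_0}|\psi|\leq C\|\psi\|_{L^1(Z)}^\alpha\|\psi\|_{L^\infty(G)}^{1-\alpha}.
\end{equation}

\begin{prop}\label{aeplane}
For almost every $H$, the area measures of the sets in Theorem \ref{planes} are admissible.
\end{prop}

\begin{proof}
Write $H=\{x\cdot e=p\}$ with $|e|=1$. Let $X_e$ be the set of $x\in\partial\Omega$ at which the angle between $e^\perp$ and $T_x\partial\Omega$, for the metric $g(x)$, is not a Brjuno angle. This includes the points of tangency. For fixed $x$, the set of $e$ with $x\in X_e$ is negligible. By Fubini's theorem, $X_e$ has zero area for almost every $e$. For such $e$, the coarea inequality shows that $X_e\cap H$ has zero $(d-2)$-dimensional Hausdorff measure for almost every $p$. Fix such an $H$.

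Let $\Sigma$ be a component of $H\cap\Omega$. It is a bounded open subset of $H$. So its relative boundary, which lies in $\partial\Omega$, has positive $(d-2)$-dimensional measure. It therefore contains a point $x_0\notin X_e$. Near $x_0$ the hyperplane is transversal to $\partial\Omega$, and $\Sigma$ coincides with $H\cap\Omega$. The part of $\Sigma$ in a small ball around $x_0$ has a Brjuno angle at $x_0$, and the area measure of $\Sigma$ satisfies \eqref{lower} on it. Corollary \ref{adm} applies.

In the analytic case, a subset of $H\cap\Omega$ of positive area meets some component $\Sigma$ in a set $Z$ of positive area. Let $\|\phi\|=1$. The function $U_\phi$ is harmonic on $(-2,2)\times\Omega$ and satisfies the boundary condition. By analytic regularity up to the boundary \cite[Chapter 6]{Mo}, for $|s|\leq1$ the function $U_\phi(s,\cdot)$ extends holomorphically to a fixed complex neighbourhood of $\overline\Omega$, where it is bounded by $e^{C\Lambda}$. Apply \eqref{vess} in the complexification of $H$, with $G_0=\overline\Sigma$. This turns \eqref{specnu} for $\Sigma$ into \eqref{specnu} for $Z$, with $\Phi$ multiplied by a constant.
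\end{proof}

\section{Propagation of smallness for the heat equation}\label{sec4}
In this section $u(t)=e^{t\Delta}u_0$. Recall that $\|u(t)\|$ is nonincreasing.

\subsection{Admissible measures}
Let $\nu$ be admissible, let $J\subset(0,T)$ have positive measure, and let $\cO$ be any positive number such that
$$\cO\geq\int_J\|u(t)\|_{L^1(\nu)}\,dt .$$
The next lemma recovers $U_\phi$ from the time derivatives of $u$. This device is classical, see \cite{LO}, and it was recently used for boundary observations in \cite{CLL}.

\begin{lem}\label{interp}
There are $\alpha\in(0,1)$ and $C_2$ with the following property. If $0<\tau\leq\min(1,t)$ and $|J\cap(t-\tau,t)|\geq\tau/2$, then for all $\Lambda\geq1$,
$$\|u(t)\|\leq e^{\Phi(\Lambda)+C_2/\tau}\Big(\cO^\alpha\|u(t-\tau)\|^{1-\alpha}+e^{-\tau\Lambda^2/2}\|u(t-\tau)\|\Big).$$
\end{lem}

\begin{proof}
Let $b=\|u(t-\tau)\|$. For a Borel function $f$ with $|f|\leq1$, put
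$$\psi(w)=\int_Mu(t+\tau w,x)f(x)\,d\nu(x).$$
By \eqref{sob}, $\psi$ is holomorphic and bounded by $C\tau^{-\sigma/2}b$ on $\{\operatorname{Re}w>-7/8\}$. The set $Z=\{w\in[-3/4,0]:t+\tau w\in J\}$ has measure at least $1/4$, and $\|\psi\|_{L^1(Z)}\leq\cO/\tau$. So \eqref{vess} gives $|\psi(w)|\leq e^{C/\tau}\cO^\alpha b^{1-\alpha}$ for $|w|\leq1/2$. Use Cauchy's estimates and take the supremum over $f$:
$$\|\partial_t^ju(t)\|_{L^1(\nu)}\leq j!\,(2/\tau)^j\,e^{C/\tau}\cO^\alpha b^{1-\alpha},\qquad j\geq0 .$$
We have $\cosh(s\sqrt{-\Delta})u(t)=\sum_j\frac{s^{2j}}{(2j)!}(-\partial_t)^ju(t)$ in $\cH^\sigma$, and $j!/(2j)!\leq1/j!$. Hence, for $|s|\leq1$,
$$\|\cosh(s\sqrt{-\Delta})u(t)\|_{L^1(\nu)}\leq e^{(C+2)/\tau}\cO^\alpha b^{1-\alpha}.$$
For the high frequencies,
$$\|\cosh(s\sqrt{-\Delta})\Pi^\Lambda u(t)\|_{\cH^\sigma}\leq b\sup_{\lambda>\Lambda}(1+\lambda)^\sigma e^{\lambda-\tau\lambda^2}\leq e^{C/\tau}e^{-\tau\Lambda^2/2}\,b .$$
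This also bounds $\|\Pi^\Lambda u(t)\|$. It remains to apply \eqref{specnu} to $\phi=\Pi_\Lambda u(t)$, and to use \eqref{sob}.
\end{proof}

\begin{prop}\label{obsprop}
Every admissible measure satisfies \eqref{obs}. If $\Phi(\Lambda)\leq C\Lambda^{3/2}$ and $J=(0,T)$, one can take $C_J=e^{C'(1+T^{-3})}$.
\end{prop}

\begin{proof}
For large $j$, set $L_j=(1+\alpha)^j$, let $\Lambda_j$ be the largest power of $2$ with $\Phi(\Lambda_j)\leq\alpha^2L_j/2$, and set $\tau_j=4L_j/\Lambda_j^2$. The indices $j$ with $\Lambda_j=2^p$ satisfy $L_j<2\alpha^{-2}\Phi(2^{p+1})$. As $L_j$ is geometric, \eqref{Phi} gives
$$\sum_j\tau_j\leq C\sum_p4^{-p}\Phi(2^{p+1})<\infty .$$
Also $\Lambda_j\leq L_j^{2/3}$, so that $1/\tau_j\leq L_j^{1/3}$.

Choose an interval $I\subset(0,T)$ with $|I\setminus J|\leq|I|/8$. Then choose $j_1$ such that $\sum_{j\geq j_1}\tau_j\leq|I|/4$, and such that $\tau_j\leq1$ and $C_2/\tau_j+\log2\leq\alpha^2L_j/2$ for $j\geq j_1$. We select intervals $(t_j-\tau_j,t_j)$, $j\geq j_1$, moving to the left from the right end of $I$. At stage $j$ we examine consecutive intervals of length $\tau_j$, and select the first one of which $J$ fills at least half. The rejected intervals have total length at most $2|I\setminus J|\leq|I|/4$, and the selected ones at most $|I|/4$. So we never leave $I$, and every stage ends. By construction $t_{j+1}\leq t_j-\tau_j$.

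Assume that $\|u(t_{j+1})\|\leq e^{L_{j+1}}\cO$. The same bound then holds at time $t_j-\tau_j$, and Lemma \ref{interp} gives
$$\|u(t_j)\|\leq e^{\alpha^2L_j/2+C_2/\tau_j}\big(e^{(1-\alpha^2)L_j}+e^{-2L_j+L_{j+1}}\big)\cO\leq e^{L_j}\cO .$$
The assumption holds for all large $j$, because $\|u(t_{j+1})\|\leq\|u_0\|$ and $\cO>0$. By downward induction, $\|u(T)\|\leq e^{L_{j_1}}\cO$, which is \eqref{obs}.

If $\Phi(\Lambda)\leq C\Lambda^{3/2}$, then $\tau_j\leq CL_j^{-1/3}$. When $I=J=(0,T)$, we can therefore take $L_{j_1}\leq C'(1+T^{-3})$.
\end{proof}

With Corollary \ref{adm} and Proposition \ref{aeplane}, this proves the observability statements in Theorems \ref{control} and \ref{planes}.

\subsection{A moving point}
Let $Q$ be the compact set chosen after \eqref{path}.

\begin{lem}\label{slice}
There are $C_3,\rho_0>0$ such that, for $\Lambda\geq1$, $\phi\in V_\Lambda$ with $\|\phi\|\geq1$, $x\in Q$ and $\rho\leq\rho_0$, the set $\{|\phi|\leq\rho^{C_3\Lambda}\}$ fills less than half of $B(x,\rho)$.
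\end{lem}

\begin{proof}
We may assume $\|\phi\|=1$. Let $U=\int_0^sU_\phi\,ds'$, and consider balls centred at $(0,x)$. On $\{s=0\}$ we have $U=0$ and $|\nabla U|=|\phi|$. Lemma \ref{doubling} gives $S(\rho)\geq\rho^{C\Lambda}$, and hence $\sup_{B_\rho}|\nabla U|\geq\rho^{C\Lambda}$. Let $Z$ fill at least half of $B(x,\rho)$. By the gradient estimate of \cite[Theorem 5.1]{LM}, applied to $\{0\}\times Z$ after a dilation by $1/\rho$,
$$\sup_{B_\rho}|\nabla U|\leq C\big(\sup_Z|\phi|\big)^\alpha\big(\sup_{B_{2\rho}}|\nabla U|\big)^{1-\alpha}.$$
The constants do not depend on $\rho$, because the dilated coefficients are uniformly Lipschitz. The last supremum is at most $e^{C\Lambda}$. So $\sup_Z|\phi|>\rho^{C_3\Lambda}$ if $C_3$ is large.
\end{proof}

\begin{prop}\label{obsmoving}
Let $\Gamma^*(t)=\Gamma(T-t)$. Almost surely there is $C$ such that
$$\|u(T)\|\leq C\int_0^T|u(t,\Gamma^*(t))|\,dt\qquad\text{for all }u_0\in L^2(M).$$
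\end{prop}

\begin{proof}
Constants may depend on $T$. For large $j$, put
$$b_j=2^{-j/2}T,\qquad I_j=[b_j-4^{-j},b_j],\qquad\varepsilon_j=2^{-C_3j^22^j}.$$
For a unit vector $\phi\in V_{2^j}$ and $t\in I_j$, let $u_\phi(t)=e^{(t-b_j)\Delta}\phi$, so that $1\leq\|u_\phi(t)\|\leq e$. The interval $I_j$ contains at least $c\,2^{(d+2)j}$ of the times $iT/n_j$, which we call sample times. Condition on all the $\xi_{j',i}$ with $j'\neq j$. The positions of $\Gamma^*$ at the sample times are then independent, and uniformly distributed in balls of radius $2^{-j^2}$ centred in $Q$. By Lemma \ref{slice}, for fixed $\phi$, the probability that $|u_\phi(t,\Gamma^*(t))|\leq\varepsilon_j$ at all sample times is at most $2^{-c2^{(d+2)j}}$.

By Weyl's law, $\dim V_{2^j}\leq C2^{dj}$. By \eqref{sob}, there is therefore a net of the unit sphere of $V_{2^j}$, with at most $\exp(Cj^22^{(d+1)j})$ points, such that every $u_\phi$ is within $\varepsilon_j/2$ of some $u_{\phi'}$, $\phi'$ in the net, uniformly on $I_j\times M$. By the Borel--Cantelli lemma, almost surely for all large $j$ and all unit $\phi\in V_{2^j}$,
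$$\max_{t\in I_j}|u_\phi(t,\Gamma^*(t))|\geq\varepsilon_j/2 .$$
The function of $t$ on the left has Lipschitz constant at most $e^{C2^j}$. Hence, for some $C_4$,
\begin{equation}\label{lowmov}
\int_{I_j}|u_\phi(t,\Gamma^*(t))|\,dt\geq e^{-C_4j^22^j}.
\end{equation}

Now let $u$ be any solution, and let $\cO>0$ bound the integral in the statement. The distance from $I_j$ to $b_{j+1}$ is at least $c\,2^{-j/2}$. So $\|\Pi^{2^j}u(t)\|_{\cH^\sigma}\leq e^{-c2^{3j/2}}\|u(b_{j+1})\|$ for $t\in I_j$ and $j$ large. Applying \eqref{lowmov} to $\Pi_{2^j}u(b_j)$, we get for large $j$
$$\|u(b_j)\|\leq e^{C_4j^22^j}\big(\cO+e^{-c2^{3j/2}}\|u(b_{j+1})\|\big).$$
Set $L_j=C_4j^22^j+1$. For $j$ large, independently of $u$, we have $L_{j+1}\leq c2^{3j/2}$. Then $\|u(b_{j+1})\|\leq e^{L_{j+1}}\cO$ implies $\|u(b_j)\|\leq e^{L_j}\cO$. Downward induction concludes, as in Proposition \ref{obsprop}.
\end{proof}

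\section{Control for heat equations on thin sets}\label{sec5}
By \eqref{sob} and \eqref{duhamel}, the solution of \eqref{heat} satisfies
\begin{equation}\label{apriori}
\sup_{t\geq0}\|y(t)\|_{\cH^{-\sigma}}\leq C\big(\|y_0\|+|\mu|((0,T)\times M)\big).
\end{equation}

\subsection{End of the proofs of Theorems \ref{control}, \ref{planes} and \ref{moving}}
Let $\mu_0$ be the measure $1_J\,dt\,d\nu$, or $dt\,\delta_{x=\Gamma(t)}$. By Proposition \ref{obsprop} for the set $T-J$, or by Proposition \ref{obsmoving},
$$\|e^{T\Delta}w\|\leq C\|e^{(T-t)\Delta}w\|_{L^1(\mu_0)}$$
for every finite sum $w$ of eigenfunctions. So $e^{(T-t)\Delta}w\mapsto-(y_0,e^{T\Delta}w)$ is a bounded linear form on a subspace of $L^1(\mu_0)$. By the Hahn--Banach theorem it is represented by some $f\in L^\infty(\mu_0)$. Taking $w=e_k$ and $\mu=f\mu_0$ in \eqref{duhamel} gives $(y(T),e_k)=0$ for all $k$.\qed

\subsection{Sufficiency of the condition on times}
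By \eqref{BMspec} and the Hahn--Banach theorem, there is $C_5$ with the following property. For $\Lambda\geq1$ and $z\in L^2(M)$ there is $f\in L^\infty(E)$ such that
$$\Pi_\Lambda(z+f1_E)=0,\qquad\|f\|_{L^\infty}+\|z+f1_E\|\leq e^{C_5\Lambda}\|z\| .$$
Let $\tau_n=t_{n+1}-t_n$ and define $\Lambda_{n+1}=\tau_n\Lambda_n^2/(2C_5)$. Then
$$\log\Lambda_n=2^n\Big(\log\Lambda_0-\sum_{j<n}2^{-j-1}\log\frac{2C_5}{\tau_j}\Big).$$
By \eqref{timecond}, this is at least $2^n$ if $\Lambda_0$ is large. At time $t_n$, choose $f_n$ as above with $z=y(t_n^-)$ and $\Lambda=\Lambda_n$. The numbers $a_n=\|y(t_n^-)\|$ satisfy
$$a_{n+1}\leq e^{-\tau_n\Lambda_n^2}e^{C_5\Lambda_n}a_n=e^{-2C_5\Lambda_{n+1}}e^{C_5\Lambda_n}a_n .$$
So $e^{2C_5\Lambda_n}a_n$ is nonincreasing. It follows that $\|f_n\|_{L^\infty}$ and $\|y(t_n)\|$ are at most $Ce^{-C_5\Lambda_n}\|y_0\|$. Hence $y$ vanishes from time $\lim t_n$ on. This proves Theorem \ref{times}(i).\qed

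\subsection{Necessity of the condition on times}
Let $\mu$ be carried by $\overline J\times\overline E$, and assume that $y_0\neq0$ and $y(T)=0$. Then $y=0$ on $[T,\infty)$. We shall construct a sequence in $J$ which satisfies \eqref{timecond}.

By \eqref{apriori}, after multiplication by a constant, $\mu$ has total mass at most $1$ and $\|y(t)\|_{\cH^{-\sigma}}\leq1$ for all $t$. Then
\begin{equation}\label{tail}
\|\Pi^Re^{D\Delta}y(t)\|\leq CD^{-\sigma/2}e^{-DR^2/2},\qquad0<D\leq1,\quad R\geq0 .
\end{equation}
Fix a ball $O$ at positive distance from $E$. The Gaussian upper bound for the heat kernel \cite{SC}, on $M$ or on its double, gives
\begin{equation}\label{gauss}
e^{t\Delta}(x,x')\leq Ce^{-c/t},\qquad x\in O,\quad x'\in\overline E,\quad0<t\leq1 .
\end{equation}
We say that $\mathcal P(b,D)$ holds if
$$\|\Pi_{1/D}\,y(t)\|\geq e^{-1/D}\qquad\text{for all }t\in[b,b+D].$$
The next lemma says that after a pause, the control needs some time to remove the low frequencies.

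\begin{lem}\label{pause}
There are $c_0\in(0,1/2)$ and $\Lambda_*\geq1$ with the following property. Let $\Lambda\geq\Lambda_*$ and $b\geq1/\Lambda$. If $(b-1/\Lambda,b)$ does not meet $\overline J$ and $\|y(b^-)\|\geq e^{-\Lambda}$, then $\mathcal P(b,c_0/\Lambda)$ holds.
\end{lem}

\begin{proof}
We have $z:=y(b^-)=e^{\Delta/\Lambda}y(b-1/\Lambda)$. By \eqref{tail}, $\|\Pi^{R\Lambda}z\|\leq C\Lambda^{\sigma/2}e^{-R^2\Lambda/2}$. Taking $R=2$ gives $\|\Pi_{2\Lambda}z\|\geq e^{-\Lambda}/2$ for large $\Lambda$. Hence $\|\Pi_{2\Lambda}e^{\rho\Delta}z\|\geq e^{-6\Lambda}$ for $0\leq\rho\leq1/\Lambda$. Now apply \eqref{BMspec} to $\Pi_{R\Lambda}e^{\rho\Delta}z$, with a large fixed $R$:
$$\|e^{\rho\Delta}z\|_{L^2(O)}\geq e^{-CR\Lambda-6\Lambda}-C\Lambda^{\sigma/2}e^{-R^2\Lambda/2}\geq e^{-C_6\Lambda}.$$

Let $D=c_0/\Lambda$ and $t\in[b,b+D]$, and put $\rho=t-b+D\leq1/\Lambda$. The difference $e^{D\Delta}y(t)-e^{\rho\Delta}z$ is the heat potential, at time $t+D$, of the restriction of $\mu$ to $[b,t]\times M$. By \eqref{gauss} it is at most $Ce^{-c/(2D)}$ on $O$. Using \eqref{tail} once more,
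\begin{align*}
\|\Pi_{1/D}\,y(t)\|&\geq\|e^{D\Delta}y(t)\|_{L^2(O)}-\|\Pi^{1/D}e^{D\Delta}y(t)\|\\
&\geq e^{-C_6\Lambda}-Ce^{-c\Lambda/(2c_0)}-CD^{-\sigma/2}e^{-\Lambda/(2c_0)} .
\end{align*}
If $c_0$ is small and then $\Lambda_*$ is large, this is at least $e^{-\Lambda/c_0}=e^{-1/D}$.
\end{proof}

Choose $k$ with $(y_0,e_k)\neq0$. By \eqref{duhamel}, $(y(t),e_k)\to(y_0,e_k)$ as $t\to0^+$. So $\mathcal P(0,D_0)$ holds for some small $D_0\leq1/\Lambda_*$. Set $t_0=0$.

Assume that $\mathcal P(t_n,D_n)$ holds, with $D_n\leq D_0$. Then $y(t_n+D_n/4)\neq0$. The free heat flow is injective and $y$ vanishes for large times, so $\overline J$ meets $[t_n+D_n/4,\infty)$. Let $t_{n+1}$ be its first point in this half-line, and set
$$\tau_n=t_{n+1}-t_n\geq\frac{D_n}4,\qquad D_{n+1}=\frac{c_0D_n^2}{8\tau_n}\leq\frac{D_n}2 .$$
We claim that $\mathcal P(t_{n+1},D_{n+1})$ holds.

If $\tau_n\leq D_n/2$, then $[t_{n+1},t_{n+1}+D_{n+1}]\subset[t_n,t_n+D_n]$, and the claim follows from $\mathcal P(t_n,D_n)$. Otherwise let $\Lambda=8\tau_n/D_n^2\geq4/D_n\geq\Lambda_*$. The interval $(t_n+D_n/4,t_{n+1})$ does not meet $\overline J$, and its length is at least $D_n/4\geq1/\Lambda$. Following the frequencies below $1/D_n$ through this interval, we get
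$$\|y(t_{n+1}^-)\|\geq e^{-\tau_n/D_n^2}e^{-1/D_n}\geq e^{-\Lambda}.$$
The claim now follows from Lemma \ref{pause}.

The construction therefore never stops. The recursion for $D_n$ gives, for all $n$,
$$\sum_{j<n}2^{-j-1}\log\frac{c_0}{8\tau_j}=\log\frac1{D_0}-2^{-n}\log\frac1{D_n}\leq\log\frac1{D_0}.$$
As $\tau_j\leq T$, the increasing sequence $(t_n)_{n\geq1}$ in $\overline J$ satisfies \eqref{timecond}. Replace each $t_n$ by a point of $J$ at distance less than $\frac14\min(\tau_{n-1},\tau_n)$. The new gaps are at least $\tau_n/2$, so we obtain such a sequence in $J$. This proves Theorem \ref{times}(ii).\qed

\end{document}
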